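# Failure of scalar mode stability for Myers–Perry black holes in every even dimension D ≥ 6

Claude

*Autonomous unpublished manuscript*

**Abstract.** The massless wave equation has no exponentially growing modes on subextremal Kerr, Kerr–de Sitter or five-dimensional Myers–Perry black holes. We prove that this fails in every even dimension $D\ge6$. An explicit open set of subextremal, asymptotically flat, vacuum Myers–Perry black holes carries infinitely many smooth, finite-energy, exponentially growing solutions of $\Box_g\psi=0$. Growing modes persist for a small positive cosmological constant. They occur whenever the stationary Killing field and the horizon generator span a spacelike plane at one point of the exterior, and we determine exactly when this happens.

## 1. Introduction

### 1.1 The problem and previous results

Can a solution of $\Box_g\psi=0$ grow exponentially outside a Myers–Perry black hole [MP]? The best previous results are the following.

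* **$D=4$.** Whiting [W] excluded growing modes on Kerr. Boundedness and decay hold in the full subextremal range [DRS]. Hintz [H] recently proved mode stability on all subextremal Kerr–de Sitter spacetimes.
* **$D=5$.** Cvetič, Pope, Whiting and Zhang [CPWZ] excluded growing modes. Peters [P] proved that trapping is normally hyperbolic in the full subextremal range, and deduced Price's law assuming real mode stability. Partial results with positive cosmological constant are in [SW].
* **$D\ge6$.** Waves decay when there is no rotation [Sc]. Numerical studies with one spin found no scalar instability [MI, CSY, PG], although Igata [I] found stably bound light rays for $D=6$. To my knowledge the problem with general spins was open. The ultraspinning instabilities of [EM, DFMS] concern a different equation, the linearized Einstein equation.

Growing scalar modes have been constructed rigorously on Kerr after adding a mass [SR], a negative cosmological constant [Do], or a potential or artificial deformation of the metric [M1]. Friedman's instability [F], proved in [M2], assumes that the ergoregion does not meet a horizon, and that proof does not produce modes.

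### 1.2 Results

Let $d=D-1$ and $n=\lfloor d/2\rfloor$. Put $\epsilon=1$ for even $D$ and $\epsilon=2$ for odd $D$. Write points of $S=\mathbb S^{d-1}$ as $(\nu_0,\nu_1e^{i\phi_1},\dots,\nu_ne^{i\phi_n})$, with $\nu_0$ omitted for odd $D$. The *axes* are the sets $\{\nu_j=0\}$, $j\ge1$. For a mass parameter $\mu>0$ and spins $a_1,\dots,a_n\ge0$, set

$$\Pi=\prod_j(r^2+a_j^2),\qquad U=\frac{\mu r^\epsilon}{\Pi},\qquad \Delta=1-U,\qquad F=\nu_0^2+\sum_j\frac{r^2\nu_j^2}{r^2+a_j^2}.$$

The Myers–Perry metric is

$$g=-dt^2+\frac F\Delta dr^2+\gamma_r+\frac UF\Big(dt-\sum_ja_j\nu_j^2d\phi_j\Big)^2,$$

$$\gamma_r=r^2d\nu_0^2+\sum_j(r^2+a_j^2)(d\nu_j^2+\nu_j^2d\phi_j^2).$$

It is *subextremal* if $\Delta$ has a positive zero and the largest one, $r_+$, is simple. The exterior is $\mathbb R_t\times X$, where $X=(r_+,\infty)\times S$. The stationary field and the horizon generator are

$$T=\partial_t,\qquad K=\partial_t+\sum_j\Omega_j\partial_{\phi_j},\qquad \Omega_j=\frac{a_j}{r_+^2+a_j^2}.$$

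A function $u$ has *weight* $m\in\mathbb Z^n$ if $\partial_{\phi_j}u=im_ju$ for all $j$. A *growing mode* is a smooth solution $\psi=e^{-i\omega t}u\ne0$ of $\Box_g\psi=0$ with $\operatorname{Im}\omega>0$ that extends smoothly to the future event horizon and has $u\in H^1$ near infinity. In particular it has finite energy.

Our criterion is:

> **(★)** At some point of the exterior, $T$ and $K$ span a spacelike 2-plane.

**Theorem 1.** *Suppose a subextremal Myers–Perry metric satisfies (★). Then there are a nonempty open cone $\mathcal C\subset\mathbb R^n$ and $c>0$ such that every sufficiently large $m\in\mathcal C\cap\mathbb Z^n$ is the weight of a growing mode with*

$$\operatorname{Re}\omega\ge\max(0,m\cdot\Omega)+c|m|,\qquad 0<\operatorname{Im}\omega\le e^{-c|m|}.$$

*Moreover, there is a solution with data in $C_c^\infty(X)$ for which $\sup_X(|\psi|+|\partial_t\psi|)$ grows exponentially as $t\to\infty$.*

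**Theorem 2.**

*(a) A subextremal metric satisfies (★) if and only if there are two spins $a=a_i>0$, $b=a_j>0$ and a radius $r>r_+$ with*

$$U\,a^2b^2(a-b)^2(r^2-r_+^2)^2>\Delta\,r^2\big[(r_+^2+ab)(r^2+ab)+r_+^2(a-b)^2\big]^2.\tag{1}$$

*(b) Let $D\ge6$ be even and fix $0<a_1\le r_+$. For all sufficiently large $a_2,\dots,a_n$, the metric with $\mu=\Pi(r_+)/r_+$ is subextremal and satisfies (★). An explicit example is $D=6$, $\mu=202$, $(a_1,a_2)=(1,10)$.*

*(c) If $D$ is odd, no subextremal metric satisfies (★).*

Condition (1) is open. So mode stability and uniform boundedness both fail on a nonempty open set of parameters in every even dimension $D\ge6$. The condition needs two unequal nonzero spins, so it is never met in the singly spinning or equal-spin families.

**Theorem 3.** *Let $(\mu,a)$ be subextremal and satisfy (★). For all sufficiently small $\lambda>0$, the Kerr–de Sitter metric of [GLPP] with these parameters and $\operatorname{Ric}=(D-1)\lambda g$ has infinitely many exponentially growing modes that are smooth up to both future horizons.*

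I do not claim that (★) is necessary for instability. Mode stability in odd dimensions $D\ge7$ is not decided here.

### 1.3 Method

The starting point is the approach of Peters [P]. He writes the five-dimensional dual metric as a signed sum of squares adapted to the Killing fields, reduces the null dynamics to sign conditions on explicit radial functions, and feeds these into semiclassical estimates. One of his inequalities, used to exclude zero-frequency bound states, implies that $m\cdot d\phi$ is never timelike when $m\cdot\Omega=0$.

In Section 2 we make a reduction of this kind in every dimension and find that this property fails for even $D\ge6$. There are then light rays with negative energy with respect to both $T$ and $K$. They can reach neither infinity nor the horizon. A wave concentrated on them loses energy by tunnelling in either direction, and therefore grows. This is Friedman's mechanism, and the resulting frequencies are not superradiant. The regime in Theorem 2(b) was suggested by the black-brane limit of [EM] and the bound states on Kerr branes in [CL].

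Sections 3 and 4 give the proof. It does not use separation of variables.

## 2. Geometry

### 2.1 The dual metric

Let $g_0=-dt^2+\gamma_r$ and $\theta=dt-\sum a_j\nu_j^2d\phi_j$. Then $g_0^{-1}(\theta,\theta)=-F$ and $g_0^{-1}\theta=-Y$, where

$$Y=\partial_t+\sum_j\frac{a_j}{r^2+a_j^2}\partial_{\phi_j}.$$

The formula for the inverse of a rank-one perturbation gives

$$g^{-1}=-\partial_t^2-BY^2+G,\qquad B=\frac U{F\Delta},\qquad G=\frac\Delta F\partial_r^2+\gamma_r^{-1}.\tag{2}$$

The corresponding determinant formula shows that $\det g$ does not depend on $\mu$. Hence the volume form is the flat one, $dt\,dx$, with $dx=JF\,dr\,dS$ and $J=r^{1-\epsilon}\Pi$.

For $\xi\in\mathbb R^n$ define

$$\alpha_\xi=\sum_j\frac{a_j\xi_j}{r^2+a_j^2},\qquad A_\xi=G(\xi\cdot d\phi,\xi\cdot d\phi)=\sum_j\frac{\xi_j^2}{(r^2+a_j^2)\nu_j^2},\qquad\rho=1+B,$$

$$V_\xi=\frac{B\alpha_\xi}\rho,\qquad q_\xi=\frac{B\alpha_\xi^2}{\rho}-V_\xi^2,\qquad W_\xi=\frac{A_\xi}\rho-q_\xi.\tag{3}$$

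Off the axes, completing the square gives

$$|-\sigma\,dt+\xi\cdot d\phi|_g^2=A_\xi-\sigma^2-B(\sigma-\alpha_\xi)^2=\rho\big[W_\xi-(\sigma-V_\xi)^2\big].\tag{4}$$

### 2.2 Proof of Theorem 2

We first show that (★) is equivalent to the following condition:

$$\text{for some }\xi\text{ with }\xi\cdot\Omega=0,\ \text{ the covector }\xi\cdot d\phi\text{ is timelike at a point }p\text{ off the axes.}\tag{5}$$

If (★) holds, then by continuity it holds at a point off the axes. There the span of $\partial_t$ and the $\partial_{\phi_j}$ is Lorentzian and orthogonal to the $(r,\nu)$ directions. It therefore contains a timelike vector orthogonal to $T$ and $K$, and the dual covector satisfies (5).

Conversely, (5) and (4) force $\alpha_\xi\ne0$, so $\Omega\ne0$. Then $T$ and $K$ span a plane annihilated by a timelike covector, and such a plane is spacelike.

**(a)** By (4), $\xi\cdot d\phi$ is timelike exactly when $U\alpha_\xi^2>\Delta FA_\xi$. By Cauchy–Schwarz,

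$$FA_\xi\ge r^2\|\xi\|_r^2,\qquad\text{where }\ \|\xi\|_r=\sum_j\frac{|\xi_j|}{r^2+a_j^2}.$$

Equality is attained, or approached from off the axes, at $\nu_0=0$ and $\nu_j^2=|\xi_j|/\sum_k|\xi_k|$. So (5) holds if and only if

$$U\alpha_\xi^2>\Delta r^2\|\xi\|_r^2\quad\text{for some }r>r_+\text{ and some }\xi\perp\Omega.\tag{6}$$

For fixed $r$, the function $|\alpha_\xi|$ attains its maximum over the polytope $\{\|\xi\|_r\le1,\ \xi\perp\Omega\}$ at a vertex. A vertex lies on an edge of the cross-polytope $\{\|\xi\|_r\le1\}$, so it has at most two nonzero coordinates. If also $\alpha_\xi\neq0$, it must be a multiple of $\xi=e_i/\Omega_i-e_j/\Omega_j$, where $a=a_i$ and $b=a_j$ are positive. For this $\xi$,

$$\alpha_\xi=\frac{(a^2-b^2)(r^2-r_+^2)}{(r^2+a^2)(r^2+b^2)},\qquad
\|\xi\|_r=\frac{(a+b)\big[(r_+^2+ab)(r^2+ab)+r_+^2(a-b)^2\big]}{ab\,(r^2+a^2)(r^2+b^2)}.$$

Substituting into (6) gives (1).

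**(b)** Scale so that $r_+=1$, and put $a=a_1\in(0,1]$ and $b=a_2$. For $r\ge1$,

$$-\frac{rU'}{U}=\sum_j\frac{2r^2}{r^2+a_j^2}-1>0.$$

So $r=1$ is the largest zero of $\Delta$, and it is simple. As $a_2,\dots,a_n\to\infty$ with $r$ fixed,

$$U\to\frac{r(1+a^2)}{r^2+a^2},\qquad\Delta\to\frac{(r-1)(r-a^2)}{r^2+a^2}.$$

The left side of (1) minus the right side, divided by $b^4$, therefore tends to

$$\frac{r(1+a^2)(r-1)}{r^2+a^2}\Big[a^2(r-1)(r+1)^2-(1+a^2)r(r-a^2)\Big]=r(1+a^2)(r-1)(a^2r-1).$$

This is positive at $r=2/a^2$.

In the example, $r_+=1$. At $r=2$ we have $U=101/130$, and (1) multiplied by $130$ reads $7{,}362{,}900>6{,}406{,}100$.

**(c)** Again take $r_+=1$. Put $x=r^2-1$, $c_k=(1+a_k^2)^{-1}$ and $s_2=\sum_{k<l}c_kc_l$. Subextremality gives $\sum c_k>1$, so

$$\frac{\Delta r^2}U=\prod_k(1+c_kx)-1-x\ge s_2x^2.$$

The bracket in (1) is at least $H=(1+a^2)(1+b^2)=(c_ic_j)^{-1}$. To contradict (1) it therefore suffices to show $s_2H^2\ge a^2b^2(a-b)^2$.

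If $ab\le1$, this follows from $s_2H^2\ge H\ge(a-b)^2$. If $ab\ge1$, use $s_2\ge c_ic_j+(c_i+c_j)(1-c_i-c_j)$ to get

$$s_2H^2\ge a^2b^2(a^2+b^2)+3a^2b^2-1\ge a^2b^2(a-b)^2.\qquad\blacksquare$$

### 2.3 The mode equation

Let $L=-\rho^{-1}\operatorname{div}(G\,d\,\cdot)$, with the divergence taken with respect to $dx$. We use its Friedrichs realization on $L^2(X,\rho\,dx)$. Its quadratic form is $\|\nabla u\|^2$, where $|\nabla u|^2=\rho^{-1}G(du,d\bar u)$. By (2) and (3), for $u$ of weight $m$ the equation $\Box_g(e^{-i\omega t}u)=0$ is

$$\big(L-q_m-(\omega-V_m)^2\big)u=0.\tag{7}$$

Put $\Omega^{\rm in}=\Omega$ and $\Omega^{\rm out}=0$. Section 3 uses only the following three properties. "Invariant" means independent of the $\phi_j$.

**(P1)** The functions $V_\xi$ and $q_\xi$ are smooth, real, bounded and invariant. They are linear and quadratic in $\xi$ respectively. At the inner and outer ends of $X$, $V_\xi$ tends uniformly to $\xi\cdot\Omega^{\rm in}$ and $\xi\cdot\Omega^{\rm out}$.

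This holds because $B/\rho\in(0,1)$ tends to $1$ at the horizon and to $0$ at infinity.

**(P2)** Off the axes, for $u$ of weight $m$ and invariant $w$,

$$|\nabla u|^2-q_m|u|^2\ge W_m|u|^2,\qquad (L-q_m)(e^{im\cdot\phi}w)=e^{im\cdot\phi}(L+W_m)w.$$

Moreover $W_\xi\ge c|\xi|^2$ on each compact subset of $X$.

The first two statements hold because $G$ has no cross terms between $\phi$ and $(r,\nu)$. For the third, note that the slices $\{t=\text{const}\}$ are spacelike and that $\xi\cdot d\phi-V_\xi dt$ is orthogonal to $dt$. By (4), $\rho W_\xi$ is thus the squared length of $\xi\cdot d\phi$ in the induced Riemannian metric. Hence $\xi_j^2\le\rho W_\xi\,g(\partial_{\phi_j},\partial_{\phi_j})$.

**(P3)** There are a point $p$ off the axes and a unit vector $\xi^0$ with

$$V_{\xi^0}(p)-\sqrt{W_{\xi^0}(p)}>\max(\xi^0\cdot\Omega^{\rm in},\xi^0\cdot\Omega^{\rm out}).$$

Under (★), this follows from (5) and (4), after changing the sign of $\xi$ if necessary.

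## 3. A square-integrable solution

**Proposition 4.** *Assume (P1)–(P3). There are an open cone $\mathcal C\ni\xi^0$ and $c>0$ with the following property. For every sufficiently large $m\in\mathcal C\cap\mathbb Z^n$, equation (7) has a nonzero solution $u\in\operatorname{Dom}L$ of weight $m$ with*

$$\operatorname{Re}\omega\ge\max(m\cdot\Omega^{\rm in},m\cdot\Omega^{\rm out})+c|m|,\qquad0\le\operatorname{Im}\omega\le e^{-c|m|}.$$

As in Tang–Zworski [TZ], we pass from a quasimode to a pole by a maximum principle. Here a sign condition on the real axis takes the place of meromorphic continuation.

**Proof.** Let $h=1/|m|$, and let $\xi=hm$ range over a small compact neighbourhood of $\xi^0$ in the unit sphere. Set

$$\sigma_\xi=V_\xi(p)-\sqrt{W_\xi(p)},\qquad v=V_\xi-\sigma_\xi,\qquad q=q_\xi,\qquad W=W_\xi,\qquad z=h\omega-\sigma_\xi.$$

Thus $v(p)=\sqrt{W(p)}>0$. By (P1) and (P3) there is a compact set $X_0=\{r_1\le r\le r_2\}$, with $p$ in its interior, outside which $v$ is bounded above by a negative constant. By (P2) we can then fix $\delta>0$ such that, for all $\xi$ under consideration,

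$$v\le-10\delta\ \text{ outside }X_0,\qquad W\ge200\delta^2\ \text{ on }X_0.$$

On the weight-$m$ part of $\operatorname{Dom}L$ consider

$$Q_\eta(z)=h^2L-q-(z-v)^2-i\eta\mathbf 1_{X\setminus X_0},$$

where $0\le\eta\le1$ and $z=\sigma+i\tau$ with $|\sigma|\le\delta$ and $0\le\tau\le\delta$. Equation (7) is $Q_0(z)u=0$.

Norms and integrals refer to $\rho\,dx$, and inner products are linear in the first slot. Throughout, $h$ is small, and constants are independent of $h,\xi,\eta,z$. In Steps 1–3, $u$ is any element of the domain and $f=Q_\eta(z)u$. Since $L$ is self-adjoint,

$$\operatorname{Im}\langle u,f\rangle=2\tau\int(\sigma-v)|u|^2+\eta\|u\|^2_{X\setminus X_0}.\tag{8}$$

**Step 1: an Agmon estimate in the barrier.** We claim that for some $c_0>0$,

$$\|u\|_{\{|v|\le6\delta\}}+\|h\nabla u\|_{\{|v|\le6\delta\}}\le CE,\qquad E:=\|f\|+e^{-c_0/h}\|u\|.\tag{9}$$

Let $0\le\chi\le1$ be a smooth function of $v$ supported in $\{|v|\le9\delta\}\subset X_0$, and put $w=\chi u$. Integration by parts gives

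$$\operatorname{Re}\langle f,\chi w\rangle+\big\|h|\nabla\chi|u\big\|^2=\|h\nabla w\|^2-\int\big(q+\operatorname{Re}\,(z-v)^2\big)|w|^2.$$

On the support of $\chi$ we have $\operatorname{Re}\,(z-v)^2\le100\delta^2$. By (P2), the right side is at least $100\delta^2\|w\|^2$. It is also at least $\|h\nabla w\|^2-C\|w\|^2$. Hence

$$\|w\|+\|h\nabla w\|\le C\|f\|+C\big\|h|\nabla\chi|u\big\|.$$

Fix a smooth function $0\le\vartheta\le1$ of $v$, equal to $1$ for $|v|\le6\delta$ and to $0$ for $|v|\ge9\delta$. Take

$$\chi=\frac{e^{c_0\vartheta/h}-1}{e^{c_0/h}-1},\qquad\text{so that}\qquad h|\nabla\chi|\le Cc_0\Big(\chi+\frac1{e^{c_0/h}-1}\Big).$$

For small $c_0$, the term $Cc_0\|w\|$ is absorbed on the left. This proves (9).

**Step 2: a resolvent bound.** We claim that

$$\tau\|u\|\le CE.\tag{10}$$

Let $j$ be a smooth nondecreasing function of $v$, equal to $0$ for $|v|\le2\delta$ and to $\operatorname{sgn}v$ for $|v|\ge3\delta$. Since $j=-1$ outside $X_0$,

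$$\operatorname{Im}\langle f,ju\rangle=h^2\operatorname{Im}\int\bar u\,\nabla u\cdot\nabla j+2\tau\int(v-\sigma)\,j\,|u|^2+\eta\|u\|^2_{X\setminus X_0}.$$

The product $(v-\sigma)j$ is nonnegative everywhere and is at least $2\delta$ where $|v|\ge3\delta$. By (9), the first term on the right is $O(E\|u\|)$. So $\tau\|u\|^2_{\{|v|\ge3\delta\}}\le CE\|u\|$. The same bound holds on $\{|v|\le3\delta\}$ by (9), and (10) follows.

**Step 3: two good vertical lines.** We claim that there are $\sigma_-\in[-\delta,-\delta/2]$ and $\sigma_+\in[\delta/2,\delta]$ such that

$$\operatorname{Im}\langle u,f\rangle\ge-Ch^{-2d-2}\|f\|^2\qquad\text{whenever }\sigma=\sigma_\pm.\tag{11}$$

Let $P(\sigma)$ be the Dirichlet realization of $h^2L-q-(\sigma-v)^2$ on the relatively compact open set $\{v>2\delta\}$. Denote its eigenvalues by $\lambda_1(\sigma)\le\lambda_2(\sigma)\le\cdots$. For $-\delta\le\sigma<\sigma'\le\delta$, the min–max principle gives

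$$\lambda_k(\sigma')-\lambda_k(\sigma)\ge2\delta(\sigma'-\sigma).$$

By domain monotonicity and Weyl's bound on $X_0$, at most $Ch^{-d}$ indices satisfy $\lambda_k(-\delta)\le1$. So the set of $\sigma\in[-\delta,\delta]$ with $\min_k|\lambda_k(\sigma)|<h^{d+1}$ has measure $O(h)$. Choose $\sigma_\pm$ outside this set, and let $\sigma=\sigma_\pm$.

Let $\chi$ now be a fixed smooth function of $v$, equal to $0$ for $v\le3\delta$ and to $1$ for $v\ge4\delta$. Then

$$P(\sigma)(\chi u)=\chi f+[h^2L,\chi]u+\big((z-v)^2-(\sigma-v)^2\big)\chi u.$$

The commutator term has norm $O(E)$ by (9). The last term has norm $O(\tau\|u\|)$, which is $O(E)$ by (10). Hence $\|\chi u\|\le Ch^{-d-1}E$. Together with (9), this gives $\|u\|_{\{v\ge-3\delta\}}\le Ch^{-d-1}E$.

Since $\sigma-v\ge2\delta$ where $v\le-3\delta$,

$$\int(\sigma-v)|u|^2\ge2\delta\|u\|^2-Ch^{-2d-2}E^2\ge-C'h^{-2d-2}\|f\|^2.$$

In the last inequality, the exponentially small multiple of $\|u\|^2$ was absorbed. Now (8) gives (11).

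**Step 4: a quasimode.** Let $w$ be an invariant bump function of width $h^{1/2}$ in the variables $(r,\nu)$, centred at $p$, with $\|w\|=1$. Put $u_0=e^{im\cdot\phi}w$.

We have $\|h^2Lw\|\le Ch$. On the support of $w$, both $W-v^2$ and $v-v(p)$ are $O(h^{1/2})$. By (P2),

$$\big\|Q_\eta(z)u_0-(2zv(p)-z^2)u_0\big\|\le Ch^{1/2}.\tag{12}$$

**Step 5: a kernel for each $\eta>0$.** Put $\tau_1=h^{1/4}$ and $R=[\sigma_-,\sigma_+]+i[0,\tau_1]$.

For $z\in R$ and a large constant $M$, the operator $Q_\eta(z)-iM\mathbf 1_{X_0}$ is $h^2L$ plus a bounded function whose imaginary part is at most $-\eta$. It is therefore invertible. Multiplication by $\mathbf 1_{X_0}$ is compact from $\operatorname{Dom}L$ to $L^2$, so $Q_\eta(z)$ is Fredholm of index zero.

Suppose $Q_\eta(z)$ is injective for all $z\in R$. Then

$$\mathcal H(z)=\operatorname{Im}\langle Q_\eta(z)^{-1}u_0,u_0\rangle$$

is harmonic near $R$. By (10), $\|Q_\eta(z)^{-1}\|\le C/\tau$ for $\tau\ge h$. On the boundary of $R$ we have:

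* $\mathcal H\ge0$ on the bottom, by (8);
* $\mathcal H\ge-C/\tau_1$ on the top;
* $\mathcal H\ge-Ch^{-2d-2}$ on the vertical sides, by (11).

The harmonic function

$$\Phi(z)=\frac{2\cos(\tau/\tau_1)\cosh(\sigma/\tau_1)}{\cosh(\delta/(2\tau_1))}$$

is positive on $R$ and at least $1$ on the vertical sides. By the minimum principle, $\mathcal H+C/\tau_1+Ch^{-2d-2}\Phi\ge0$ on $R$. At $z_0=ih^{1/3}$, the value of $\Phi$ is smaller than any power of $h$. Hence

$$\mathcal H(z_0)\ge-Ch^{-1/4}.$$

On the other hand, applying $Q_\eta(z_0)^{-1}$ to (12) gives

$$\langle Q_\eta(z_0)^{-1}u_0,u_0\rangle=\frac{1+O(h^{1/6})}{2ih^{1/3}v(p)+h^{2/3}},\qquad\text{so}\qquad\mathcal H(z_0)=-\frac{1+o(1)}{2v(p)}\,h^{-1/3}.$$

These two statements are contradictory once $h$ is below a threshold independent of $\eta$. So for every $\eta\in(0,1]$ there are $z_\eta\in R$ and $u_\eta$ with $\|u_\eta\|=1$ and $Q_\eta(z_\eta)u_\eta=0$.

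**Step 6: the limit $\eta\to0$.** Fix $h$, and apply (8) with $f=0$. If $\operatorname{Im}z_\eta=0$, then $u_\eta$ vanishes outside $X_0$. Otherwise $\int(\operatorname{Re}z_\eta-v)|u_\eta|^2\le0$, so

$$9\delta\|u_\eta\|^2_{X\setminus X_0}\le C\|u_\eta\|^2_{X_0}.$$

In both cases $\|u_\eta\|_{X_0}\ge c>0$.

The $u_\eta$ are bounded in $\operatorname{Dom}L$. Along a sequence $\eta\to0$, we therefore have $z_\eta\to z\in R$, and $u_\eta\to u$ weakly in $\operatorname{Dom}L$ and strongly in $L^2(X_0)$. Thus $u\ne0$ and $Q_0(z)u=0$.

By (10), $\operatorname{Im}z\le Ce^{-c_0/h}$. Since $v\le-10\delta$ at both ends, $\sigma_\xi\ge\max(\xi\cdot\Omega^{\rm in},\xi\cdot\Omega^{\rm out})+10\delta$. So $\omega=(\sigma_\xi+z)/h$ satisfies the stated bounds. ∎

## 4. Behaviour at the horizon

We now show that the frequency in Proposition 4 is not real, and that the solution is smooth at the future horizon.

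Put $y=r-r_+$, $\ell=J\Delta$ and $\kappa=\Delta'(r_+)/2$. Then $\ell(0)=0$ and $\ell_1:=\partial_y\ell(0)=2\kappa J(r_+)>0$. After multiplication by $-\rho JF$, equation (7) takes the form

$$\partial_y(\ell\,\partial_yu)+\operatorname{div}_S(\Gamma_y\,d_Su)+\Big(\frac{k^2}\ell+\beta\Big)u=0,\qquad k=J(r_+)(\omega-m\cdot\Omega).\tag{13}$$

Here $\Gamma_y=JF\gamma_r^{-1}$ is positive definite. Both $\Gamma_y$ and the function $\beta$ are smooth up to $y=0$, and $\beta$ is real if $\omega$ is real. Since $\rho\asymp1/y$, the condition $u\in\operatorname{Dom}L$ gives

$$\int_0^{y_0}\!\!\int_S\Big(y|\partial_yu|^2+|d_Su|^2+\frac{|u|^2}y\Big)dS\,dy<\infty.\tag{14}$$

Equation (7) is elliptic with real-analytic coefficients, so $u$ is real-analytic on $X$.

**Lemma 5.** *If $\omega$ is real and $k\ne0$, then $u=0$.*

**Proof.** We adapt Kato's argument [K]. Define $s$ by $ds=-dy/\ell$, so that $y\asymp e^{-\ell_1s}$ as $s\to\infty$. In this proof, norms are in $L^2(S)$ and primes denote $\partial_s$. Equation (13) becomes

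$$u''-\mathcal Au+(k^2+\ell\beta)u=0,\qquad\mathcal A=-\ell\operatorname{div}_S(\Gamma_yd_S\,\cdot)\ge0.$$

For large $s$ we have $\mathcal A'\le-c\mathcal A$ as quadratic forms. By (14), $\|u'\|^2+\langle\mathcal Au,u\rangle+\|u\|^2$ is integrable in $s$.

Let $\mathcal E=\|u'\|^2+k^2\|u\|^2-\langle\mathcal Au,u\rangle$. For large $s$,

$$\mathcal E'=-\langle\mathcal A'u,u\rangle-2\operatorname{Re}\langle\ell\beta u,u'\rangle\ge c\langle\mathcal Au,u\rangle-Cy\big(\mathcal E+\langle\mathcal Au,u\rangle\big)\ge-Cy\,\mathcal E.$$

Since $y$ is integrable in $s$, a positive value of $\mathcal E$ would give a positive lower bound for all later $s$. But $\mathcal E$ is integrable. So $\mathcal E\le0$ for $s\ge s_0$.

Next let $w=s^Nu$ and

$$\mathcal E_N=\|w'\|^2+\Big(k^2-\frac1s+\frac{N(N+1)}{s^2}\Big)\|w\|^2-\langle\mathcal Aw,w\rangle.$$

The equation gives

$$(s^2\mathcal E_N)'=(4N+2)s\|w'\|^2+(2k^2s-1)\|w\|^2-\langle(s^2\mathcal A)'w,w\rangle-2\operatorname{Re}\langle(s+s^2\ell\beta)w,w'\rangle.$$

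Enlarge $s_0$, independently of $N$, so that for $s\ge s_0$ this is at least

$$s\big(4N\|w'\|^2+k^2\|w\|^2-4\|w\|\|w'\|\big).$$

It is then nonnegative whenever $Nk^2\ge1$. We also have the identity

$$s^{-2N}\mathcal E_N=\mathcal E+\frac Ns\big(\|u\|^2\big)'+\Big(\frac{N(2N+1)}{s^2}-\frac1s\Big)\|u\|^2.\tag{15}$$

Suppose $u(s_1)\ne0$ for some $s_1\ge s_0$. By (15), $\mathcal E_N(s_1)>0$ for some large $N$. Then $\mathcal E_N>0$ for all $s\ge s_1$. Since $\mathcal E\le0$, (15) gives $(\|u\|^2)'>0$ for all large $s$, which contradicts integrability.

So $u$ vanishes near the horizon, and hence everywhere by analyticity. ∎

**Lemma 6.** *Let $\operatorname{Im}\omega>0$ and $\zeta=-ik/\ell_1=-i(\omega-m\cdot\Omega)/(2\kappa)$. Then $y^{-\zeta}u$ is smooth up to $y=0$.*

**Proof.** Note that $\operatorname{Re}\zeta>0$.

*Tangential regularity.* Let $\mathcal V$ be the space of functions on $(0,y_0)\times S$ that vanish at $y_0$, with squared norm given by (14). Cutting off at $y\sim\varepsilon$ shows that $C_c^\infty$ is dense in $\mathcal V$. The form associated with (13) is

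$$\mathfrak a(u,w)=\iint\Big(\ell\,\partial_yu\,\partial_y\bar w+\Gamma_y(d_Su,d_S\bar w)+\Big(\frac{\zeta^2\ell_1^2}\ell-\beta\Big)u\bar w\Big)dS\,dy.$$

It is bounded on $\mathcal V$. Since $\operatorname{Re}(\bar\zeta\zeta^2)=|\zeta|^2\operatorname{Re}\zeta>0$, for small $y_0$ we have

$$\operatorname{Re}\big(\bar\zeta\,\mathfrak a(w,w)\big)\ge c\|w\|^2_{\mathcal V}.$$

Let $\chi(y)$ equal $1$ near $0$ and vanish near $y_0$. Then $\mathfrak a(\chi u,\cdot)=\langle f,\cdot\rangle$ for some $f\in C_c^\infty$. Pull this equation back by a rotation $O\in SO(d)$. The resulting forms are coercive and depend smoothly on $O$ in operator norm, and $f\circ O$ depends smoothly on $O$. By Lax–Milgram, $O\mapsto(\chi u)\circ O$ is a smooth $\mathcal V$-valued map.

Hence, near $y=0$, both $u$ and $y\partial_yu$ lie in $L^2(dy/y;H^N(S))$ for every $N$. By the Sobolev inequality in $\log y$, $u$ is bounded in every $H^N(S)$.

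*Normal regularity.* Let $\partial_y\Theta=k/\ell$. Then $e^{-i\Theta}$ is $y^\zeta$ times a smooth nonvanishing function. For $w=e^{i\Theta}u$, equation (13) reads

$$\partial_y\big(e^{-2i\Theta}\ell\,\partial_yw\big)=-e^{-2i\Theta}\big(\operatorname{div}_S(\Gamma_yd_Sw)+\beta w\big).$$

The quantity $e^{-2i\Theta}\ell\,\partial_yw=e^{-i\Theta}(\ell\,\partial_yu+iku)$ tends to zero along a sequence $y\to0$. Integrating from $0$ gives

$$\partial_yw(y)=b(y)\int_0^1x^{2\zeta}\,(\mathcal Pw)(xy)\,dx,\tag{16}$$

where $b$ is smooth and $\mathcal P$ is a family of second-order operators on $S$ that is smooth up to $y=0$.

Suppose $w=O(y^{-\gamma})$ in every $H^N(S)$, with $0\le\gamma\le\operatorname{Re}\zeta$. This is true for $\gamma=\operatorname{Re}\zeta$. By (16), $\partial_yw=O(y^{-\gamma})$ as well, so $\gamma$ can be replaced by $\max(\gamma-\frac12,0)$. After finitely many steps, $w$ and $\partial_yw$ are bounded. So $w$ is continuous up to $y=0$ in every $H^N(S)$.

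Finally, (16) shows that if $w$ is $C^j$ up to $y=0$ with values in every $H^N(S)$, then it is $C^{j+1}$. ∎

## 5. Proofs of Theorems 1 and 3

### Proof of Theorem 1

Take $u$ and $\omega$ from Proposition 4. Since $\operatorname{Re}\omega>m\cdot\Omega$, Lemma 5 gives $\operatorname{Im}\omega>0$.

The coordinates

$$t_*=t+\frac{\log y}{2\kappa},\qquad\phi_{*j}=\phi_j+\Omega_j\frac{\log y}{2\kappa}$$

differ from the usual ingoing coordinates by smooth functions of $r$, so they are regular on the future horizon. In these coordinates,

$$e^{-i\omega t}u=e^{-i\omega t_*}y^{-\zeta}u(y,\nu,\phi_*),$$

which is smooth up to $y=0$ by Lemma 6. Near infinity, $u\in\operatorname{Dom}L$ implies $u\in H^1$. So $e^{-i\omega t}u$ is a growing mode.

For the last assertion, let $u_1(r,\nu,\phi)=\overline{u(r,\nu,-\phi)}$. This has weight $m$ and solves (7) with frequency $\bar\omega$. Hence $\psi_1=e^{-i\bar\omega t}u_1$ is a solution whose norm decays like $e^{-t\operatorname{Im}\omega}$.

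Let $\psi$ be the solution with data $\psi=0$ and $\partial_t\psi=\chi u_1$ at $t=0$, where $\chi(r)\ge0$ is smooth, compactly supported and satisfies $\chi u_1\ne0$. With $\mathcal D=\partial_t+iV_m$, both $\psi$ and $\psi_1$ are annihilated by $\mathcal D^2+L-q_m$. Therefore

$$\langle\mathcal D\psi,\psi_1\rangle-\langle\psi,\mathcal D\psi_1\rangle$$

is constant in $t$, and equals $\langle\chi u_1,u_1\rangle>0$. It follows that $\|\psi(t)\|+\|\partial_t\psi(t)\|\ge ce^{t\operatorname{Im}\omega}$.

Causal curves satisfy $|dr/dt|\le C\min(1,y)$. So for $t\ge1$ the support of $\psi(t)$ has $\rho\,dx$-measure $O(t^d)$. Hence

$$\sup_X(|\psi|+|\partial_t\psi|)\ge c\,t^{-d/2}e^{t\operatorname{Im}\omega}.\qquad\blacksquare$$

### Proof of Theorem 3

Keep $U$, $F$ and $J$ as before, and put

$$\Xi_j=1+\lambda a_j^2,\qquad Z=\nu_0^2+\sum_j\frac{\nu_j^2}{\Xi_j},\qquad \Delta_0=1-\lambda r^2,\qquad\Delta=\Delta_0-U.$$

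The metric of [GLPP], in Boyer–Lindquist form, is

$$g=-Z\Delta_0dt^2+\frac F\Delta dr^2+\gamma_r+\frac UF\Big(Z\,dt-\sum_j\frac{a_j\nu_j^2}{\Xi_j}d\phi_j\Big)^2,$$

$$\gamma_r=r^2d\nu_0^2+\sum_j\frac{r^2+a_j^2}{\Xi_j}(d\nu_j^2+\nu_j^2d\phi_j^2)+\frac\lambda{Z\Delta_0}\Big(r^2\nu_0d\nu_0+\sum_j\frac{r^2+a_j^2}{\Xi_j}\nu_jd\nu_j\Big)^2.$$

For small $\lambda$, the function $\Delta$ is positive between two simple zeros $r_+(\lambda)<r_c(\lambda)$. As $\lambda\to0$, we have $r_+(\lambda)\to r_+$ and $r_c\sim\lambda^{-1/2}$. Let $X=(r_+(\lambda),r_c)\times S$. On its closure, $\Delta_0\ge U>0$.

The rank-one computation of Section 2.1 now gives

$$g^{-1}=-\frac{\partial_t^2}{Z\Delta_0}-BY^2+G,\qquad B=\frac U{F\Delta\Delta_0},\qquad Y=\partial_t+\Delta_0\sum_j\frac{a_j\,\partial_{\phi_j}}{r^2+a_j^2},$$

with $G$ as in (2). The volume form is a constant multiple of $JF\,dt\,dr\,dS$. Set

$$\rho=\frac1{Z\Delta_0}+B,\qquad\alpha_\xi=\Delta_0\sum_j\frac{a_j\xi_j}{r^2+a_j^2},\qquad A_\xi=G(\xi\cdot d\phi,\xi\cdot d\phi),$$

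and define $V_\xi,q_\xi,W_\xi$ by (3). Then (7), (P1) and (P2) hold as before. Now $B/\rho\to1$ at both ends, so $\Omega_j^{\rm in}$ and $\Omega_j^{\rm out}$ are the values of $\Delta_0a_j/(r^2+a_j^2)$ at $r_+(\lambda)$ and $r_c$.

As $\lambda\to0$, we have $\Omega^{\rm in}\to\Omega$ and $\Omega^{\rm out}\to0$, and the metric near $p$ converges to the Myers–Perry metric. So the strict inequality (P3) persists for small $\lambda$, and Proposition 4 applies.

At either horizon $r_h$ we have $U=\Delta_0$. So (13) and (14) hold there with $y=|r-r_h|$, $\kappa=|\Delta'(r_h)|/2$ and the angular velocities of that horizon. Lemma 5 gives $\operatorname{Im}\omega>0$. Lemma 6 gives smoothness up to both future horizons, as in the proof of Theorem 1. ∎
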